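\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[equation]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathrm K}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Cl}{\mathrm C\ell}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\sBr}{\mathrm{sBr}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cS}{\mathcal S}
\newcommand{\oG}{\overline G}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}

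\title{The periodic table of interacting fermions in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compare the $\K$-theoretic classification of two-dimensional free fermions with the classification of invertible phases under arbitrary interactions, in the framework of Jones--Sopenko--Thorngren. For each of the seven symmetry types with an antiunitary symmetry, we prove that the group of symmetry-protected phases is exactly the entry of Kitaev's periodic table. For the other three types, every invertible phase is a free phase stacked with a spin system on which the symmetry acts trivially. In particular, fermionic invertible phases modulo bosonic ones form a cyclic group of order $16$. The proofs are carried out on the edge algebras and are transferred to states by a bulk-edge correspondence.
\end{abstract}
\maketitle
\tableofcontents

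\section{Introduction}

Gapped phases of free fermions are organized by Kitaev's periodic table \cite{Kit09}. Freed and Moore \cite{FM} derived the table from twisted equivariant $\K$-theory. Kubota \cite{Kub16} extended their theory to $\mathrm C^*$-algebras, where the bulk-edge correspondence becomes a boundary map. All of this concerns one-particle Hamiltonians. With interactions, distinct $\K$-classes might become equivalent, and there might be phases which come from no $\K$-class. Invertible field theory predicts what should happen \cite{FH}. For lattice systems, the harder half of the prediction is completeness: a phase whose invariants vanish should be trivial.

In this paper, we settle the comparison in dimension two for all ten symmetry types, up to the classification of spin systems without symmetry. We work in the framework of Jones--Sopenko--Thorngren \cite{JST}, in which circuits are strictly local and ancillas may be infinite dimensional. There the invertible phases of two-dimensional spin systems form the Brauer group $\Br$ of certain nets of von Neumann algebras on the edge. The fermionic ones form its $\Z_2$-graded version $\sBr$. Our results are the following (Corollary \ref{cor:main}).
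\begin{itemize}
\item In type D there is an exact sequence $0\to\Br\to\sBr\to\Z_{16}\to0$, and the free chiral Majorana fermion generates the quotient.
\item In types A and C the group of invertible phases is $\Z\oplus\Br$, and the first summand is the $\K$-group.
\item In the remaining seven types, the phases which become trivial when the symmetry is forgotten form exactly the $\K$-group. It is $\Z_2$ in types AII and DIII, and zero otherwise.
\end{itemize}

Let us recall the closest earlier work. The number $16$ comes from Kitaev's study of vortices in free superconductors \cite{Kit06}. Physical classifications of interacting phases are given in \cite{FH,BCHM}. Rigorous invariants of interacting fermions were constructed by Ogata \cite{Oga}, Bachmann--Bols--Rahnama \cite{BBR} and Sopenko \cite{Sop24}. These separate phases but do not show that the list of phases is complete. For spin systems with a finite symmetry group, the edge anomaly of Else--Nayak \cite{EN} is known to be complete for actions on chains and for states with symmetric entanglers \cite{SS,BDDC}. See also \cite{TPF} for $\U(1)$-symmetries, and \cite{Any} for the classification of topological orders up to invertible phases. In \cite{JST} it is shown that $\Br$ and $\sBr$ are nonzero.

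Three things are not proved here. First, we do not compute $\Br$. It is conjectured to be $\Z$ \cite{Kub25,JST}, and it carries a real-valued central charge \cite{Sop26}. Second, for antiunitary types we classify the symmetry-protected phases, and do not determine which nonzero elements of $\sBr$ admit the symmetry. Third, by a free phase we mean a phase whose edge is a free fermion net. We do not compare strictly local circuits with evolutions having tails.

Section \ref{sec:2} collects facts on nets and on cutting their automorphisms. In Section \ref{sec:3} we prove the exact sequence for type D. The key point is that a net is bosonic as soon as its grading is a product of commuting local involutions. In Section \ref{sec:4} we give a criterion for the equivalence of two twisted actions of a compact group, and in Section \ref{sec:5} we apply it to the ten types. Section \ref{sec:6} passes from the edge to the bulk.

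\subsection*{Notations}
\begin{itemize}
\item All algebras are $\Z_2$-graded, with grading automorphism $\Theta$. Tensor products and commutants are graded, and homomorphisms preserve the grading. Tensor products of von Neumann algebras are spatial.
\item For a homogeneous unitary $u$ of degree $|u|$, we put $\Ad(u)(x)=(-1)^{|u||x|}uxu^*$. Then $\Ad(u)\Ad(v)=\Ad(uv)$ and
\begin{equation}\label{eq:self}
\Ad(u)(u)=(-1)^{|u|}u.
\end{equation}
A \emph{Majorana} is an odd self-adjoint unitary.
\item $H$ is the separable graded Hilbert space whose even and odd parts are both infinite dimensional.
\item $I^{+r}$ is the $r$-neighbourhood of $I$. The words \emph{near} and \emph{far} refer to a distance which depends only on the spreads and widths of the objects at hand. It does not depend on positions or on group elements.
\item $H^*(\Gamma;-)$ is group cohomology with Borel cochains. For $\phi\colon\Gamma\to\Z_2$, we write $\T_\phi$ and $\Z_\phi$ for the modules on which $g$ acts by $(-1)^{\phi(g)}$. By \cite{Wig}, a compact Lie group satisfies $H^n(\Gamma;\Z_2)=H^n(B\Gamma;\Z_2)$ and $H^3(\Gamma;\T_\phi)=H^4(B\Gamma;\Z_\phi)$. Also $H^n(\R;\Z_2)=H^n(\R;\T)=0$ for $n\ge2$.
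\end{itemize}

\section{Invertible nets and truncations}\label{sec:2}

We begin with the definitions of \cite{JST}, omitting the $\mathrm C^*$-completion, which plays no role.

\begin{defn}
A \emph{net} over $\Z^m$ is a unital $*$-algebra $A$ which is the union of von Neumann algebras $A_I$ with separable predual, indexed by the finite sets $I\subset\Z^m$. We require normal unital inclusions $A_I\subset A_J$ for $I\subset J$, and that $A_I$ and $A_J$ supercommute when $I\cap J=\emptyset$. For an infinite set $X$ we put $A_X=\bigcup_{I\subset X}A_I$. An \emph{isomorphism} of nets is a $*$-isomorphism which, together with its inverse, maps the algebra of each $I$ normally into that of $I^{+r}$. Here $r$ is fixed and is called the \emph{spread}.
\end{defn}

Nets are over $\Z$ until Section \ref{sec:6}. Put $S=\bigotimes_\Z\B(H)$. A net $A$ is \emph{invertible} if $A\otimes B\cong S$ for some net $B$. Two nets are \emph{equivalent} if they become isomorphic after tensoring with $S$. The classes of invertible nets form the group $\sBr$. The group $\Br$ is defined in the same way from trivially graded nets and $S^0=\bigotimes_\Z\B(\ell^2)$. Since $S$ absorbs every net of the form $\bigotimes_x\B(H_x)$, there is a homomorphism $\Br\to\sBr$.

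\begin{lem}\label{lem:local}
For an invertible net $A$ there is $r$ with the following properties.
\begin{enumerate}
\item $A_I$ is contained in the von Neumann algebra generated by the $A_{\{x\}^{+r}}$, $x\in I$.
\item An element which supercommutes with $A_{\Z\setminus I}$ lies in $A_{I^{+r}}$. It is a scalar if $I=\emptyset$.
\item An automorphism which is trivial on $A_{\Z\setminus I}$ is $\Ad(u)$ for a homogeneous unitary $u\in A_{I^{+r}}$, unique up to a scalar.
\end{enumerate}
\end{lem}
\begin{proof}
Identify $A\otimes B$ with $S$, with spread $\ell$. The algebra $A_I\otimes1$ lies in the algebra generated by the sites $S_{\{y\}}$ with $y\in I^{+\ell}$, and $S_{\{y\}}\subset A_{\{y\}^{+\ell}}\otimes B_{\{y\}^{+\ell}}$. Slicing with an even locally normal state of $B$ gives (1). An element as in (2) supercommutes with all sites outside $I^{+\ell}$. So it lies in $S_{I^{+\ell}}$, and we slice again.

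If $\gamma$ is as in (3), then $\gamma\otimes\id$ fixes the sites outside $I^{+\ell}$. Hence it is $\Ad(u)$ with $u$ homogeneous in $S_{I^{+\ell}}\cong\B(H)$. This $u$ supercommutes with $B$, whose graded center is trivial by (2). Therefore $u\in A$.
\end{proof}

By (1), identities between automorphisms can be checked on short intervals.

\begin{defn}
A \emph{truncation} at $p$ of an automorphism $\gamma$ is an automorphism which equals the identity on $A_{<p-\ell}$ and equals $\gamma$ on $A_{>p+\ell}$. We call $\ell$ its \emph{width}.
\end{defn}

Two truncations of $\gamma$ differ by some $\Ad(u)$, by Lemma \ref{lem:local}. We also note that
\begin{equation}\label{eq:comm}
\text{a truncation $\rho$ of $\Theta$ commutes with every truncation $\beta$ far to its right.}
\end{equation}
Indeed, let $x$ be localized in a short interval. If $x$ is to the left of the midpoint of the two cuts, $\beta$ fixes $x$ and $\rho(x)$. Otherwise $\rho$ acts as $\Theta$ on $x$ and on $\beta(x)$.

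Let $\rho_p$ be the automorphism of $S$ which applies the grading at the sites $>p$. For a linear or antilinear automorphism $\gamma$ of $S$, write $\gamma\rho_p\gamma^{-1}=\Ad(u_p)\rho_p$. If $q$ is far to the right of $p$, and $P$ is the grading operator of the interval $(p,q]$, then $\rho_p\rho_q=\Ad(P)$ gives
\begin{equation}\label{eq:P}
\gamma(P)\in\T\,u_pu_qP.
\end{equation}
Hence $\ind\gamma:=|u_p|\in\Z_2$ is independent of $p$. It is additive for compositions and for tensor products. It can be computed with any truncation $\Ad(v)\rho_p$ in place of $\rho_p$, since this replaces $u_p$ by $\gamma(v)u_pv^*$. This is the Majorana part of the index in \cite{GNVW,FPPV}.

\begin{exmp}\label{ex:shift}
Write $S=S^0\otimes\Cl$, where $\Cl$ is generated by anticommuting Majoranas $\xi_j$, two at each site. The shift $\sigma\colon\xi_j\mapsto\xi_{j+1}$ has index $1$.
\end{exmp}

\begin{lem}\label{lem:trunc}
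Let $A\otimes B\cong S$ and let $\gamma$ be a linear automorphism of $A$. Then $\gamma\otimes\id_S$ has a truncation if and only if $\ind(\gamma\otimes\id_B)=0$. In this case there is one at every point, with width and spread bounded in terms of the spread of $\gamma$. For $A=S$, the automorphism $\gamma$ itself has such truncations if $\ind\gamma=0$.
\end{lem}
\begin{proof}
Necessity follows by computing the index of a truncation once on the far left and once on the far right.

For the converse, first let $A=S$ and take $r$ larger than the spread. Put
\[
W=S_{(p-r,p+r]},\qquad F_-=W\cap\gamma(S_{\le p}),\qquad F_+=W\cap\gamma(S_{>p}).
\]
We have $S_{\le p-r}\subset\gamma(S_{\le p})\subset S_{\le p+r}$, and sites split off as tensor factors. So $\gamma(S_{\le p})=S_{\le p-r}\otimes F_-$, and likewise $\gamma(S_{>p})=F_+\otimes S_{>p+r}$. It follows that $W=F_-\otimes F_+$.

Thus $F_\pm$ are graded factors of type I, and each contains a site. Either both are isomorphic to $\B(H)$, or both are isomorphic to $\B(H)\otimes\Cl_1$. On $W$ we have $\gamma\rho_p\gamma^{-1}=\id\otimes\Theta$, which is implemented by an even unitary in the first case and by an odd one in the second. So if $\ind\gamma=0$, some automorphism $\Ad(v)$ of $W$ carries $F_-$ and $F_+$ to $S_{(p-r,p]}$ and $S_{(p,p+r]}$. Then $\Ad(v)\gamma=\gamma_-\otimes\gamma_+$, and $\id\otimes\gamma_+$ is a truncation of $\gamma$.

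For general $A$, the exchange of the two copies of $A$ in $A\otimes(A\otimes B)$ conjugates $\gamma\otimes\id_S$ to $\id_A\otimes(\gamma\otimes\id_B)$. We truncate the latter and conjugate back.
\end{proof}

\begin{exmp}\label{ex:free}
Let $M$ be the net of the free chiral Majorana fermion on the line, discretized by unit intervals. Its complex conjugate $\overline M$ is the fermion of opposite chirality. By \cite[Theorem C and its proof]{JST}, $M$ is invertible and the non-chiral net $M\otimes\overline M$ is equivalent to $S$.

Let $D=M\otimes M$ be the complex chiral fermion. For a smooth real function $h$, multiplication of the field by $e^{ih}$ defines an automorphism $\beta[h]$ of spread $0$. If $f$ has compact support, then $\beta[f]=\Ad(W(f))$ for an even local unitary $W(f)$. The level one current algebra relation reads
\begin{equation}\label{eq:current}
\beta[h](W(f))=\exp\Big(\frac{i}{2\pi}\int hf'\Big)W(f);
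\end{equation}
see \cite{CR}. We choose the chirality of $M$ so that the sign is as written.
\end{exmp}

\section{The graded Brauer group}\label{sec:3}

The goal of this section is the following theorem.

\begin{thm}\label{thm:16}
There is an exact sequence
\[
0\to\Br\to\sBr\to\Z_{16}\to0
\]
in which $[M]$ is mapped to a generator.
\end{thm}

For an invertible net $A$ with inverse $B$, put $o(A)=\ind(\Theta_A\otimes\id_B)$. By Lemma \ref{lem:trunc}, it vanishes exactly when the grading of $A\otimes S$ has a truncation. So it does not depend on $B$, and it defines a homomorphism $o\colon\sBr\to\Z_2$.

Assume $o(A)=0$ and replace $A$ by $A\otimes S$. Take truncations $\rho,\rho'$ of $\Theta$ with $\rho'$ far to the right of $\rho$, and write $\rho'=\Ad(U)\rho$. By \eqref{eq:comm}, both $\rho$ and $\rho'$ commute with $\Ad(U)$. Using \eqref{eq:self}, we obtain $\theta\in\T$ with
\begin{equation}\label{eq:theta}
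\rho'(U)=\theta U,\qquad \rho(U)=(-1)^{|U|}\theta U.
\end{equation}
This number plays the role of the spin of a vortex in \cite{Kit06}.

\begin{lem}\label{lem:theta}
The number $\theta$ defines a homomorphism $\ker o\to\T$ which is trivial on the image of $\Br$. If $\rho'$ is any truncation of $\Theta$ and $\rho'^2=\Ad(w')$, then
\[
\rho'(w')=\theta^2w',\qquad\theta^4=(-1)^{|w'|}.
\]
In particular $\theta^8=1$. Moreover $\theta(D)=e^{i\pi/4}$.
\end{lem}
\begin{proof}
Changing $\rho$ replaces $U$ by $Uv$ with $\rho'(v)=v$, which preserves the first formula of \eqref{eq:theta}. Changing $\rho'$ replaces $U$ by $vU$ with $\rho(v)=(-1)^{|v|}v$, which preserves the second. Any two choices of the pair are connected by such changes. The number $\theta$ is multiplicative for tensor products. It equals $1$ for $S$ and for trivially graded nets.

Write $\rho^2=\Ad(w)$. Then $w'$ is a multiple of $U\rho(U)w$, hence of $U^2w$. Since $\rho'(w)=w$, we get $\rho'(w')=\theta^2w'$. Applying $\rho'$ again and using \eqref{eq:self} gives the formula for $\theta^4$.

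For $D$, take smooth step functions $\chi_0,\chi_1$ rising from $0$ to $1$, with the step of $\chi_1$ far to the right. Put $\rho=\beta[\pi\chi_0]$, $\rho'=\beta[\pi\chi_1]$ and $U=W(\pi(\chi_1-\chi_0))$. Since $\int\chi_0(\chi_1-\chi_0)'=1/2$, the relation \eqref{eq:current} gives $\theta=e^{i\pi/4}$.
\end{proof}

Next we describe a local form of the Jordan--Wigner transformation. A \emph{local parity} of a net $A$ is a family $(P_n)_{n\in\Z}$ of commuting even self-adjoint unitaries, with $P_n$ localized within a bounded distance of $nL$ for a fixed $L>0$, such that $\Theta=\prod_n\Ad(P_n)$.

Given such a family, let $C$ be the net generated by two new Majoranas $a_n,a_n'$ at each point $nL$. Put $b_n=P_na_n'\in A\otimes C$. The elements $a_n,b_n$ are mutually anticommuting Majoranas. Let $A^\flat$ be their commutant, with $A^\flat_I=A^\flat\cap(A\otimes C)_I$. It does not change if some $P_n$ are replaced by $-P_n$.

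\begin{lem}\label{lem:JW}
The net $A^\flat$ is trivially graded, and $A\otimes C\cong A^\flat\otimes C$.
\end{lem}
\begin{proof}
The grading of $A\otimes C$ is $\prod_n\Ad(a_nb_n)$, which fixes $A^\flat$. An element $x$ localized in $I$ supercommutes with $a_n$ and $b_n$ unless $nL$ is near $I$. The finitely many remaining pairs generate a full matrix algebra. So $x$ is uniquely a finite sum of monomials in these pairs, with coefficients in $A^\flat$. The coefficients are localized near $I$ and depend normally on $x$. This gives the isomorphism.
\end{proof}

\begin{prp}\label{prp:parity}
If $o(A)=0$ and $\theta(A)=1$, then $A$ is equivalent to a trivially graded net.
\end{prp}
\begin{proof}
After stabilization, choose truncations $\rho^n$ of $\Theta$ at the points $nL$, with uniform width and spread, where $L$ is large. By Lemma \ref{lem:theta}, $(\rho^n)^2=\Ad(w_n)$ with $w_n$ even and fixed by $\rho^n$. A Borel square root $v_n$ of $w_n^*$ is again even and fixed by $\rho^n$. Replacing $\rho^n$ by $\Ad(v_n)\rho^n$, we may assume that all $\rho^n$ are involutions.

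Write $\rho^{n+1}=\Ad(P_n)\rho^n$. Add an ancillary site at each cut, and let $\rho^n$ act by the grading on those ancillas which lie to the right of $nL$. Composing $\rho^n$ with $\Ad(\xi)$, for a Majorana $\xi$ in the ancilla at $nL$, keeps it an involution. It changes the degrees of $P_{n-1}$ and $P_n$. Working outwards from $n=0$, we can therefore make all $P_n$ even.

The $\rho^n$ commute by \eqref{eq:comm}, so we may normalize $P_n^2=1$. Every $\rho^m$ fixes $P_n$. For $m=n,n+1$ this is the condition $\theta=1$, and for other $m$ the automorphism $\rho^m$ acts on $P_n$ as $\id$ or $\Theta$. Hence the $P_n$ commute. Finally $\Ad(P_{-N}\cdots P_{N-1})=\rho^{-N}\rho^N$ agrees with $\Theta$ on any given element for large $N$. So $(P_n)$ is a local parity, and Lemma \ref{lem:JW} applies.
\end{proof}

\begin{prp}\label{prp:inj}
If $Y$ is a trivially graded net with $Y\otimes S\cong S$, then $Y\otimes S^0\cong S^0$.
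\end{prp}
\begin{proof}
Let $\Phi\colon Y\otimes S\to S$ be an isomorphism. Put $\rho_p'=\Phi(\id\otimes\rho_p)\Phi^{-1}=\Ad(u_p)\rho_p$. As in \eqref{eq:P}, the degree of $u_p$ is independent of $p$. Composing $\Phi$ with the shift of Example \ref{ex:shift} if necessary, we make it even.

Take an interval $I$ around $p$ which contains the support of $u_p$ and one more site at each end. The involutions $\rho_p$ and $\rho'_p$ agree outside $I$. On $S_I$ they are implemented by even self-adjoint unitaries $Q$ and $Q'$. Because of the two extra sites, the four joint eigenspaces of $Q$ and the grading operator are infinite dimensional, and the same holds for $Q'$. So there is an even unitary $v_p\in S_I$ with $v_pQ'v_p^*=Q$.

Now compose $\Phi$ with $\prod_n\Ad(v_{nL})$, where $L$ is large. The new isomorphism intertwines $\id\otimes\rho_{nL}$ and $\rho_{nL}$ for every $n$. Up to signs, it therefore preserves the local parities given by the grading operators of the blocks $(nL,(n+1)L]$. Hence $(Y\otimes S)^\flat\cong S^\flat$. For these local parities, $(Y\otimes S)^\flat=Y\otimes S^\flat$. The net $S^\flat$ is a tensor product of trivially graded factors of type $\mathrm I_\infty$, one for each block, so $S^\flat\cong S^0$.
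\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:16}]
The map $\Br\to\sBr$ is injective by Proposition \ref{prp:inj}. Suppose $o(A)=0$ and $\theta(A)=1$. By Proposition \ref{prp:parity}, $A$ and its inverse are equivalent to trivially graded nets $Y$ and $Y'$. Proposition \ref{prp:inj} gives $Y\otimes Y'\otimes S^0\cong S^0$. So $Y$ defines an element of $\Br$.

Consequently $\theta$ embeds $(\ker o)/\Br$ in the group of eighth roots of unity, and $\sBr/\Br$ has order dividing $16$. In this quotient $2[M]=[D]$ has order $8$ by Lemma \ref{lem:theta}. So $[M]$ has order $16$.
\end{proof}

The proof also shows that $o(M)=1$.

\section{Twisted group actions on nets}\label{sec:4}

Let $G$ be a compact Lie group with a continuous homomorphism $\phi\colon G\to\Z_2$ and a central element $z\in\ker\phi$ of order two. Put $\oG=G/\langle z\rangle$. Fix a Borel function $s\colon G\to\{\pm1\}$ with $s(zg)=-s(g)$. The formula $s(g)s(h)s(gh)=(-1)^{\tau(g,h)}$ defines the cocycle $\tau$ on $\oG$ of this central extension.

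\begin{defn}
A \emph{$G$-net} is an invertible net $A$ with an action $\alpha$ of $G$ of uniformly bounded spread, such that $\alpha_z=\Theta$ and $\alpha_g$ is antilinear exactly when $\phi(g)=1$. We require $g\mapsto\psi\circ\alpha_g|_{A_I}$ to be norm continuous for every $I$ and every locally normal functional $\psi$.
\end{defn}

Let $\mathcal K$ be the $\phi$-twisted unitary representation of $G$ which contains each irreducible one with countably infinite multiplicity. We grade it by $z$. Put $S_G=\bigotimes_\Z\B(\mathcal K)$, and denote its on-site action by $\iota$. Since $\mathcal K\otimes\mathcal K'\cong\mathcal K$ for every nonzero separable representation $\mathcal K'$, the net $S_G$ absorbs all on-site ancillas. Two $G$-nets are \emph{equivalent} if they become equivariantly isomorphic after tensoring with $S_G$. Their classes form a commutative monoid $\sBr_G$.

\begin{defn}
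Let $\alpha^0,\alpha^1$ be two actions of a group on an invertible net. A \emph{junction} from $\alpha^0$ to $\alpha^1$ at $p$ is a family of automorphisms $b_g$, of uniformly bounded spread, which equal $\alpha^0_g$ far to the left of $p$ and $\alpha^1_g$ far to the right of $p$.
\end{defn}

By Lemma \ref{lem:local}, we have $b_gb_h=\Ad(w(g,h))b_{gh}$ with $w(g,h)$ localized near $p$. For junctions between two $G$-net structures we also require $b_{zg}=\Theta b_g$, and we regard $w$ as a function on $\oG\times\oG$.

\begin{lem}\label{lem:borel}
Let $\alpha^0,\alpha^1$ be continuous actions of a Lie group, with uniformly bounded spread. If a junction exists, then $b$ and $w$ can be chosen Borel. If two Borel families of automorphisms differ by $\Ad(U(g))$, with $U(g)$ in a fixed local algebra, then $U$ can be chosen Borel.
\end{lem}
\begin{proof}
For large $\ell$, put $X_0=\bigcup_g\alpha^0_g(A_{<p-\ell})$ and $X_1=\bigcup_g\alpha^1_g(A_{>p+\ell})$. Let $E$ be the set of pairs $(g,b)$, where $b$ is an automorphism with $b=\alpha^i_g$ on $X_i$ for $i=0,1$. It is a group, and its projection to the first coordinate is onto. The kernel consists of the $\Ad(u)$ with $u$ in the commutant of $X_0\cup X_1$, which lies in a fixed local algebra. In particular all these $b$ have uniformly bounded spread.

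Give $E$ the topology of convergence of $g$ and norm convergence of all $\psi\circ b^{\pm1}|_{A_I}$. Then $E$ is a Polish group. A continuous surjective homomorphism of Polish groups has a Borel section \cite[Theorem 12.17]{Kec}. This gives $b$. The same fact, together with the injectivity and continuity of $\Ad$ on homogeneous unitaries of a local algebra modulo $\T$, gives $w$ and $U$.
\end{proof}

All such families are taken Borel from now on. The degrees $n(g,h)=|w(g,h)|$ form a $2$-cocycle with values in $\Z_2$, which we call the \emph{parity} of the junction. If $n=\delta m$, we replace $b_g$ by $\Ad(\xi^{m(g)})b_g$ for a Majorana $\xi$ near $p$. The junction is then \emph{even}, which means $n=0$. For an even junction,
\[
b_g(w(h,k))\,w(g,hk)=\omega(g,h,k)\,w(g,h)\,w(gh,k)
\]
defines a $3$-cocycle $\omega$ with values in $\T_\phi$, as in \cite{EN}. If its class vanishes, we rescale $w$ so that $\omega=1$, and call the junction \emph{flat}. Parities add under tensor products. For even junctions, so do the classes of $\omega$.

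A flat junction for a group $\Gamma$ can be turned into an action by the stabilization trick of \cite{PR}. Add the ancilla $L^2(\Gamma)$ at $p$, with the $\phi$-twisted regular representation. The extended automorphisms act on $A$-valued functions on $\Gamma$ by $b_g(f)(k)=b_g(f(g^{-1}k))$. Put $v_g(k)=w(g,g^{-1}k)^*$. The identity $\omega=1$ gives
\begin{equation}\label{eq:PR}
v_g\,b_g(v_h)\,w(g,h)=v_{gh}.
\end{equation}
So $g\mapsto\Ad(v_g)b_g$ is an action.

The next proposition is a twisted, compact version of the disentangling arguments in \cite{SS,BDDC}.

\begin{prp}\label{prp:flat}
Two $G$-nets $(S,\alpha^0)$ and $(S,\alpha^1)$ which are joined by a flat junction are equivalent.
\end{prp}
\begin{proof}
The automorphisms $\alpha^1_g(\alpha^0_g)^{-1}$ have index zero. By Lemma \ref{lem:trunc}, junctions in both directions exist at every point, with uniform bounds. Let the given junction $b^0$ be at $0$, and take $L$ large. Read the superscript of $\alpha^n$ modulo $2$. For $n\ne0$, choose a junction $b^n$ from $\alpha^n$ to $\alpha^{n+1}$ at $nL$. The automorphism
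\[
c^n_g=b^n_g(\alpha^{n+1}_g)^{-1}b^{n+1}_g
\]
agrees with $b^n_g$ to the left of $(n+\frac12)L$ and with $b_g^{n+1}$ to the right of it. Hence $c^n_g=\Ad(U_n(g))\alpha^n_g$, where $U_n(g)$ is localized near $[nL,(n+1)L]$ and depends only on the image of $g$ in $\oG$.

Suppose that $b^n$ is flat, with cocycle $w_n$. We modify $b^{n+1}$ by a Majorana so that all $U_n(g)$ are even. Then
\[
\partial U_n(g,h)=U_n(g)\,\alpha^n_g(U_n(h))\,U_n(gh)^*
\]
implements $c^n_gc^n_h(c^n_{gh})^{-1}$ and satisfies the cocycle identity for $c^n$ with $\omega=1$. Therefore $w_{n+1}:=w_n^*\,\partial U_n$ implements $b^{n+1}_gb^{n+1}_h(b^{n+1}_{gh})^{-1}$. It is even and localized near $(n+1)L$, and it makes $b^{n+1}$ flat. The same argument works towards the left. So we may assume that all $b^n$ are flat and that $\partial U_n=w_nw_{n+1}$ for all $n$.

Add an ancilla $L^2(\oG)$ at each cut. Replace $b^n_g$ by $\Ad(v^n_g)b^n_g$, with $v^n$ as in \eqref{eq:PR}. This replaces $U_n(g)$ by $U'_n(g)=v^n_gv^{n+1}_gU_n(g)$, and \eqref{eq:PR} yields
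\[
U'_n(g)\,\alpha^n_g(U'_n(h))=U'_n(gh).
\]
Add one more ancilla $L^2(\oG)$ in each interval, and let $W_n$ be the even unitary given by the function $k\mapsto U'_n(k)$. Then $U'_n(g)=W_n\alpha^n_g(W_n)^*$. In other words, $c^n=\Ad(W_n)\alpha^n\Ad(W_n)^{-1}$.

For $i=0,1$, the $W_n$ with $n\equiv i$ modulo $2$ are far from each other. So $\Phi_i=\prod_{n\equiv i}\Ad(W_n)$ is an automorphism. On a short interval, $\Phi_i\alpha^i\Phi_i^{-1}$ agrees with $b^m$, where $mL$ is the nearest cut. Thus $\Phi_0\alpha^0\Phi_0^{-1}=\Phi_1\alpha^1\Phi_1^{-1}$.
\end{proof}

The presence of fermions makes both obstruction classes ambiguous.

\begin{lem}\label{lem:moves}
\begin{enumerate}
\item There is a junction from $\iota$ to $\sigma\iota\sigma^{-1}$ with parity $\tau$.
\item There is an even junction from $\iota$ to $\iota$ with $\omega(g,h,k)=(-1)^{\tau(g,h)\phi(k)}$.
\end{enumerate}
\end{lem}
\begin{proof}
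(1) Let $\Cl_1$ be generated by a Majorana $\eta$. Let $\sigma_+\colon S\otimes\Cl_1\to S$ be the isomorphism which fixes $S^0$ and the $\xi_j$ with $j\le0$, sends $\eta$ to $\xi_1$, and sends $\xi_j$ to $\xi_{j+1}$ for $j\ge1$. Let $e_g$ be the automorphism of $\Cl_1$ with $e_g(\eta)=s(g)\eta$, antilinear when $\phi(g)=1$. Then $b_g=\sigma_+(\iota_g\otimes e_g)\sigma_+^{-1}$ is a junction, with $w(g,h)=\xi_1^{\tau(g,h)}$.

(2) Take a Majorana $\xi$ and put $b_g=\Ad(\xi^{\phi(g)})\iota_g$. The even unitaries
\[
w_0(g,h)=\xi^{\phi(g)}\,\iota_g(\xi^{\phi(h)})\,\xi^{\phi(gh)}
\]
satisfy the cocycle identity on $G$ with $\omega=1$. However $w_0(zg,h)=(-1)^{\phi(h)}w_0(g,h)$. The function $w(g,h)=s(g)^{\phi(h)}w_0(g,h)$ descends to $\oG\times\oG$, and its obstruction is $(s(g)s(h)s(gh))^{\phi(k)}$.
\end{proof}

Combining these statements, we obtain the criterion used below.

\begin{cor}\label{cor:crit}
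Let $(S,\alpha)$ be a $G$-net with $\ind\alpha_g=0$ for all $g$. Then there is a junction from $\iota$ to $\alpha$. If its parity class in $H^2(\oG;\Z_2)$ is $0$ or $\tau$, then some equivalent $G$-net has an even junction from an on-site action. If the class of this even junction in $H^3(\oG;\T_\phi)$ is trivial or equal to $(-1)^{\tau\phi}$, then $(S,\alpha)$ is zero in $\sBr_G$.
\end{cor}

\section{The ten symmetry types}\label{sec:5}

On the many-body algebra, the ten types are described by the groups in Table \ref{tab} (cf.\ \cite[Section 9]{FH}). Here $G_0=\ker\phi$ and $z=-1\in G_0$. When $\phi\neq0$, the group $G$ is generated by $G_0$ and an element $T$ with the indicated relations. The last row is the strong invariant of free fermions in dimension two. It is the group $\mathrm{KF}_{n-2}$ of a point, where $\mathrm{KF}_n$ is the functor assigned to the type in \cite[Table 1]{Kub16}.

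\begin{table}[h]
\centering\small
\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{|c||c|c||c|c|c|c|c|c|c|c|}\hline
Cartan & A & AIII & AI & BDI & D & DIII & AII & CII & C & CI\\ \hline
$G_0$ & $\U(1)$ & $\U(1)$ & $\U(1)$ & $\Z_2$ & $\Z_2$ & $\Z_2$ & $\U(1)$ & $\SU(2)$ & $\SU(2)$ & $\SU(2)$\\ \hline
$TgT^{-1}$ & & $g$ & $g^{-1}$ & $g$ & & $g$ & $g^{-1}$ & $g$ & & $g$\\ \hline
$T^2$ & & $1$ & $1$ & $1$ & & $z$ & $z$ & $1$ & & $z$\\ \hline\hline
$\K$-group & $\Z$ & $0$ & $0$ & $0$ & $\Z$ & $\Z_2$ & $\Z_2$ & $0$ & $\Z$ & $0$\\ \hline
\end{tabular}
\smallskip
\caption{The ten types and the periodic table in dimension two}\label{tab}
\end{table}

\begin{exmp}\label{ex:gen}
The edges of the generators of the five nonzero $\K$-groups are the following $G$-nets, which we denote by $F$.
\begin{itemize}
\item Type D: the net $M$.
\item Type A: the net $D$, on which $e^{it}$ acts by $\beta[t]$.
\item Type C: the net $D\otimes D$, whose fields form a doublet of $\SU(2)$.
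\item Type DIII: the net $M\otimes\overline M$ with $\alpha_T=T_0\circ(\Theta\otimes\id)$. Here $T_0$ is the antilinear involution which exchanges the two factors.
\item Type AII: the net $D\otimes\overline D$ with the same formula for $\alpha_T$, on which $e^{it}$ acts by $\beta[t]\otimes\overline{\beta[-t]}$.
\end{itemize}
\end{exmp}

Let $\sBr^0_G\subset\sBr_G$ consist of the classes whose underlying net is trivial in $\sBr$.

\begin{thm}\label{thm:ten}
\begin{enumerate}
\item In types A and C, the monoid $\sBr_G$ is a group, and $\sBr_G\cong\Z\oplus\Br$. The first summand is generated by $[F]$. The second consists of trivially graded nets with the trivial action.
\item In types DIII and AII, we have $\sBr_G^0\cong\Z_2$, generated by $[F]$.
\item In types AIII, AI, BDI, CII and CI, we have $\sBr^0_G=0$.
\end{enumerate}
\end{thm}

We prepare three lemmas. Suppose first that $G$ contains a circle $\{e^{it}\}$ with $e^{i\pi}=z$, and write $\alpha_t$ for its action. A \emph{flow} is a Borel action $\beta$ of $\R$ which is a junction from the trivial action to $(\alpha_t)$.

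Flows exist after stabilization. Indeed, $\ind(\alpha_t\otimes\id_B)=0$ because $\R$ is divisible. So there is a junction, and it can be made flat because the cohomology of $\R$ vanishes. We then apply \eqref{eq:PR}. The ancilla $L^2(\R)$ sits at the cut, so the circle may be taken to act trivially on it.

Any two flows satisfy $\beta'_t=\Ad(U_t)\beta_t$. The degree of $U_t$ is additive in $t$, so it is even. Since $H^2(\R;\T)=0$, we may assume that $U$ is a cocycle, that is, $U_{s+t}=U_s\beta_s(U_t)$. If $\beta'$ is far to the right of $\beta$, then $\beta_\pi$ commutes with both flows by \eqref{eq:comm}. Hence $\beta_\pi(U_t)U_t^*$ is a scalar, and it is a Borel character of $t$. We define $k\in\R$ by
\begin{equation}\label{eq:k}
\beta_\pi(U_t)=e^{ikt/4}U_t.
\end{equation}

\begin{lem}\label{lem:k}
In types A and C, this defines an additive map $k\colon\sBr_G\to\Z$ with $\theta=e^{i\pi k/4}$. It changes sign under complex conjugation. In type A we have $k(F)=1$. In type C, all values of $k$ are even and $k(F)=2$.
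\end{lem}
\begin{proof}
Changing $\beta'$ multiplies $U_t$ on the left by an even element fixed by $\beta_\pi$, which preserves \eqref{eq:k}. Changing $\beta_t$ to $\Ad(v_t)\beta_t$, for a cocycle $v$, replaces $U_t$ by $U_tv_t^*$. Here $v_\pi\beta_\pi(v_t)=v_t\beta_t(v_\pi)$ and $\beta'_t(v_\pi)=v_\pi$. So
\[
v_\pi\beta_\pi(U_tv_t^*)v_\pi^*=e^{ikt/4}v_\pi U_t\beta_t(v_\pi^*)v_t^*=e^{ikt/4}v_\pi\beta'_t(v_\pi^*)U_tv_t^*=e^{ikt/4}U_tv_t^*.
\]
Thus $k$ does not depend on the flows. It is additive, vanishes on $S_G$, and changes sign under conjugation. Comparing \eqref{eq:k} at $t=\pi$ with \eqref{eq:theta} gives $\theta=e^{i\pi k/4}$. Hence $k\in\Z$.

For $D$, take the flows $\beta[\pm t\chi_0]$ and $\beta[\pm t\chi_1]$. By \eqref{eq:current}, $k=1$ for either sign of the charge. This gives the values $k(F)$. Finally $H^2(\SU(2);\Z_2)=0$, so in type C there is an even junction for the group $\SU(2)$ from the trivial action to $\alpha$. Its value at $z$ is a truncation of $\Theta$ whose square is implemented by an even unitary. By Lemma \ref{lem:theta}, $(-1)^k=\theta^4=1$.
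\end{proof}

\begin{lem}\label{lem:inv}
\begin{enumerate}
\item An antilinear automorphism $R$ of $S$ with $R^2=\id$ has index $0$.
\item If an antilinear automorphism $b$ satisfies $b^2=\Ad(x)$, then $x$ is even.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $R\rho_pR^{-1}=\Ad(u_p)\rho_p$. Since $R^2=\id$, we have $R(u_p)=\lambda_pu_p^*$ for a scalar $\lambda_p$. Then $u_p=R^2(u_p)=\overline{\lambda_p}^{\,2}u_p$, so $\lambda_p=\pm1$. Suppose that the $u_p$ are odd. Applying $R$ to \eqref{eq:P}, we obtain
\[
P=R^2(P)=R(u_p)R(u_q)u_pu_qP=-\lambda_p\lambda_qP
\]
whenever $p$ and $q$ are far apart. This cannot hold for all three pairs among three such points.

(2) As $b$ commutes with $b^2$, we have $b(x)=\lambda x$ with $\lambda\in\T$. Antilinearity gives $b^2(x)=x$. Now use \eqref{eq:self}.
\end{proof}

\begin{lem}\label{lem:coh}
For the seven types with $\phi\ne0$, the group $H^2(\oG;\Z_2)$ is generated by $\tau$ and $\phi^2$. The group $H^3(\oG;\T_\phi)$ is generated by $(-1)^{\tau\phi}$.
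\end{lem}
\begin{proof}
The group $\oG$ is one of $\Z_2$, $\U(1)\times\Z_2$, $\mathrm O(2)$ and $\SO(3)\times\Z_2$. In the last three cases $H^2(\oG;\Z_2)$ has dimension two. The restriction of $\tau$ to the identity component is nonzero, whereas that of $\phi^2$ is zero. This proves the first claim.

For $H^4(B\oG;\Z_\phi)$ we use the Serre spectral sequence of $B\oG\to B\Z_2$. All terms of total degree $4$ vanish for $\Z_2$ and $\U(1)\times\Z_2$. The only nonzero term is $E_2^{2,2}=\Z_2$ for $\mathrm O(2)$, and $E_2^{1,3}=\Z_2$ for $\SO(3)\times\Z_2$. In these two cases $\tau$ is $w_2$ or $w_2+\phi^2$. The reduction modulo $2$ of the twisted Bockstein of $\tau\phi$ is $(Sq^1+\phi)(\tau\phi)$. This equals $w_1^2w_2$ and $w_3\phi$ respectively, and both are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ten}]
Every element of $\sBr_G^0$ is represented by an action $\alpha$ on $S$. The homomorphism $g\mapsto\ind\alpha_g$ vanishes at $z$ and on the divisible identity component. So it vanishes on $G_0$.

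(1) Here $H^2(\oG;\Z_2)=\{0,\tau\}$ and $H^3(\oG;\T)=\Z$. Let $\Sigma\subset\sBr^0_G\times\Z$ be the set of pairs $(x,m)$ such that some representative of $x$ has an even junction of class $m$ from an on-site action. By Corollary \ref{cor:crit}, every $x$ occurs, and $(x,0)\in\Sigma$ implies $x=0$. The set $\Sigma$ is closed under addition and under complex conjugation $(x,m)\mapsto(\overline x,-m)$.

By Theorem \ref{thm:16}, the underlying class of $F^{\otimes8}$ lies in $\Br$. Tensoring with its inverse in $\Br$, equipped with the trivial action, we get $y\in\sBr_G^0$ with $k(y)\ne0$. Choose $(y,n)\in\Sigma$. Then $n\ne0$.

We claim that an element $x\in\sBr_G^0$ with $k(x)=0$ is zero. Choose $(x,m)\in\Sigma$ and suppose $m\ne0$. Conjugating $y$ if necessary, we may assume $mn<0$. Then $(|n|x+|m|y,0)\in\Sigma$, so $|n|x+|m|y=0$. Applying $k$ gives $|m|k(y)=0$, which is a contradiction. So $m=0$, and the claim follows.

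In particular $[F]+[\overline F]=0$. Now let $x\in\sBr_G$ be arbitrary. By Lemma \ref{lem:k} there is a unique $j\in\Z$ such that $x'=x-j[F]$ has $k(x')=0$. Then $\theta(x')=1$, so the underlying class of $x'$ is a unique $Y\in\Br$. By the claim, $x'-Y=0$. Thus $x=j[F]+Y$, with $j$ and $Y$ unique.

(3) In these five types, $G$ contains an involution $R$ with $\phi(R)=1$. In type CI we take $R=Tg$ with $g\in\SU(2)$ and $g^2=z$, and otherwise we take $R=T$. By Lemma \ref{lem:inv} (1), all $\alpha_g$ have index $0$, so there is a junction $b$ from $\iota$ to $\alpha$. Lemma \ref{lem:inv} (2), applied to $b_R$, shows that its parity class restricts to zero on the subgroup $\langle R\rangle$. On this subgroup $\tau$ vanishes and $\phi^2$ does not. So the parity class is $0$ or $\tau$. By Lemma \ref{lem:coh} and Corollary \ref{cor:crit}, the $G$-net is trivial.

(2) In type DIII we have $\tau=\phi^2$. By Lemma \ref{lem:coh} and Corollary \ref{cor:crit}, an element of $\sBr_G^0$ is therefore zero if the additive invariant $\ind\alpha_T$ vanishes. For $F$ this invariant is $\ind T_0+o(M)=1$. Hence $2[F]=0$, and every nonzero $x$ satisfies $x+[F]=0$. This proves the claim for DIII.

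In type AII, we first show that $\ind\alpha_T=0$. Take a flow $\beta$. Both $\alpha_T\beta_{-t}\alpha_T^{-1}$ and $\beta_t$ are flows, so they differ by even unitaries. Moreover $\beta_\pi^2=\Ad(w)$ with $w$ even, because $\theta=1$. Hence $\alpha_T\beta_\pi\alpha_T^{-1}$ and $\beta_\pi$ differ by an even unitary, as required.

So every $x\in\sBr^0_G$ has a junction from an on-site action. If $x\ne0$, its parity class is $\phi^2$ modulo $\tau$, by Lemma \ref{lem:coh} and Corollary \ref{cor:crit}. Consequently the sum of any two nonzero elements is zero. It remains to prove $[F]\ne0$.

Call a flow \emph{symmetric} if $\alpha_T\beta_t\alpha_T^{-1}=\beta_{-t}$. For such a flow write $\beta_{2\pi}=\Ad(w)$. Then $\epsilon=\alpha_T(w)w$ is a scalar, and it does not depend on the phase of $w$. Let $\Ad(v_t)\beta_t$ be another symmetric flow, with $v$ a cocycle. Then $\alpha_T(v_t)=c(t)v_{-t}$ for a character $c$ of $\R$. As $\alpha_T^2$ fixes the even element $v_t$, we get $c^2=1$ and hence $c=1$. The new implementer is $v_{2\pi}w$, and
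\[
\alpha_T(v_{2\pi}w)\,v_{2\pi}w=\epsilon\,v_{-2\pi}w^*v_{2\pi}w=\epsilon\,v_{-2\pi}\beta_{-2\pi}(v_{2\pi})=\epsilon.
\]
So $\epsilon$ is independent of the symmetric flow. Using on-site flows, we see that it is $1$ for $S_G$ and is unchanged by stabilization.

On $F$, take the symmetric flow $\beta[t\chi_0]\otimes\overline{\beta[-t\chi_0]}$. We have $\beta[2\pi\chi_0]=\Ad(u)$ with $u$ odd, since $\theta(D)^4=-1$. Then $w=u\,\alpha_T(u)^*$, and
\[
\epsilon=\alpha_T(u)\,\Theta(u)^*\,u\,\alpha_T(u)^*=-1.
\]
Therefore $[F]\neq0$.
\end{proof}

\section{The bulk-edge correspondence}\label{sec:6}

Put $\cS=\bigotimes_{\Z^2}\B(\mathcal K)$. Fix an invariant unit vector $\Omega\in\mathcal K$, and let $\psi_0$ be the corresponding product state. Finite and infinite tensor powers of $(\mathcal K,\Omega)$ are isomorphic to $(\mathcal K,\Omega)$. We use this to identify stacks of copies of $\cS$ with $\cS$.

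A \emph{$G$-circuit} is a finite composition of automorphisms $\prod_i\Ad(u_i)$, where the $u_i$ are $G$-invariant unitaries with disjoint supports of uniformly bounded diameter. Two locally normal invariant pure states are \emph{equivalent} if they are related by a $G$-circuit after stacking with $\psi_0$. The classes which have an inverse under stacking form the group $\IP_G$ of \emph{invertible phases}.

Without symmetry, the following proposition is Theorem A of \cite{JST}, which builds on \cite{FHH,Haa}. We go through the argument to check that it is equivariant.

\begin{prp}\label{prp:BE}
The group $\IP_G$ is isomorphic to the group of invertible elements of $\sBr_G$. The isomorphism is compatible with forgetting the symmetry.
\end{prp}
\begin{proof}
Let $Q$ be the set of equivariant automorphisms of the net $\cS$, modulo $G$-circuits and the relation $\gamma\sim\gamma\otimes\id$. The flip $f$ of $\cS\otimes\cS$ is a product of commuting invariant local gates, and so is $(\gamma\otimes\id)f(\gamma^{-1}\otimes\id)$. Hence $\gamma\otimes\gamma^{-1}$ is a $G$-circuit. It follows that $Q$ is an abelian group, in which composition agrees with the tensor product.

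First we show that $\gamma\mapsto\psi_0\circ\gamma^{-1}$ is an isomorphism $Q\to\IP_G$. Consider an automorphism of the algebraic tensor product of infinitely many layers $\cS$, with bounded spread in $\Z^2$. Suppose that it carries $\psi_0^{\otimes\infty}$ to a locally normal state of the form $\psi\otimes\psi_0^{\otimes\infty}$. It is then implemented by a unitary between the two GNS spaces. On the column over a finite subset of $\Z^2$, both GNS representations are multiples of the defining one. So the automorphism extends to the net with sites $\B((\mathcal K,\Omega)^{\otimes\infty})$.

If $\gamma$ fixes $\psi_0$, this applies to $\gamma^{\otimes\infty}$. Since $\gamma\otimes\gamma^{\otimes\infty}\cong\gamma^{\otimes\infty}$, we get $[\gamma]=0$, which proves injectivity. For surjectivity, let a $G$-circuit prepare $\psi\otimes\psi'$ from $\psi_0\otimes\psi_0$. Apply it to the layers $(0,1),(2,3),\dots$. Then apply its flipped inverse to the layers $(1,2),(3,4),\dots$. The resulting automorphism prepares $\psi\otimes\psi_0^{\otimes\infty}$.

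Next we compare $Q$ with $\sBr_G$. Let $y$ be the vertical coordinate, and let $r$ be larger than the spread of $\gamma$. Put
\[
E=\gamma(\cS_{y\le0})\cap\cS_{y>-r},\qquad E'=\gamma(\cS_{y>0})\cap\cS_{y\le r}.
\]
These algebras are $G$-invariant, and they are nets over $\Z$ by horizontal localization. We split off sites as in the proof of Lemma \ref{lem:trunc}, which enlarges horizontal supports by a bounded amount. This gives $\gamma(\cS_{y\le0})=\cS_{y\le-r}\otimes E$ and $E\otimes E'\cong\cS_{-r<y\le r}\cong S_G$.

So $\partial\gamma=[E]$ is an invertible element of $\sBr_G$. It is independent of $r$ and additive for tensor products. A $G$-circuit moves $\gamma(\cS_{y\le0})$ only through its gates in a horizontal strip. For large $r$ it therefore changes $E$ by an equivariant isomorphism. Thus $\partial$ is a homomorphism on $Q$.

If $A\otimes B\cong S_G$, we decompose every row of $\cS$ in this way and shift the factors $A$ upwards by one. This automorphism has $\partial\gamma=[A]$. So every invertible element is in the image.

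Finally, suppose $\partial\gamma=0$. After stabilization, $E$ and $E'$ are equivariantly isomorphic to $\cS_{-r<y\le0}$ and $\cS_{0<y\le r}$. These isomorphisms combine to an automorphism $v$ of the strip, and $v\gamma$ preserves both half-planes. Hence $\gamma$ is a product of three automorphisms, each of which is trivial on an upper or a lower half-plane. Let $\kappa$ be one of them, and let $t$ be the unit translation away from that half-plane. On any finite set, only finitely many factors of $\kappa_\infty=\bigotimes_{j\ge0}t^j\kappa t^{-j}$ act nontrivially. So $\kappa_\infty$ is an equivariant automorphism, and $\kappa_\infty\cong\kappa\otimes t\kappa_\infty t^{-1}$. Since $Q$ is abelian, $[\kappa]=0$. Therefore $\partial$ is injective.
\end{proof}

We call a phase \emph{free} if it corresponds to a multiple of the net $F$ of Example \ref{ex:gen}. By Theorem A of \cite{JST}, the group $\Br$ is the group of invertible phases of two-dimensional spin systems. Theorem \ref{thm:16}, Theorem \ref{thm:ten} and Proposition \ref{prp:BE} now give the classification.

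\begin{cor}\label{cor:main}
Consider two-dimensional invertible phases of interacting fermions.
\begin{enumerate}
\item In type D, every phase is a free phase stacked with a spin phase. The spin phases form a subgroup, and the quotient is $\Z_{16}$.
\item In types A and C, every phase is uniquely a free phase stacked with a spin phase on which the symmetry acts trivially. The free phases form a group isomorphic to $\Z$.
\item In the other seven types, the group of phases which become trivial when the symmetry is forgotten is the $\K$-group of Table \ref{tab}. Its nonzero elements are free.
\end{enumerate}
In particular, the fermionic phases without symmetry form an infinite cyclic group generated by $[M]$ if and only if the spin phases form an infinite cyclic group generated by $16[M]$.
\end{cor}

\end{document}
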